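\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{klt}{Kozma--Lubotzky theorem}
\newtheorem*{hit}{Hodge index theorem}
\newtheorem*{rkt}{Reverse Khovanskii--Teissier inequality}
\newtheorem*{mbi}{Matrix Bernstein inequality}
\newtheorem*{wrt}{Regularization theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NS}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
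\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\loss}{loss}

\begin{document}

\title{Birational actions of random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n \ge 2$ and every density $d > \frac12 - \frac1{2n}$, we show that a Gromov random group has, with high probability, only finite actions by birational transformations on varieties of dimension at most $n$, over any algebraically closed field. This fails at densities below $1/6$, already for surfaces. At every positive density, we show that the dynamical degrees of the generators are $1+O(1/\ell)$, where $\ell$ is the length of the relators. As a corollary, for $d > \frac12 - \frac1{2n}$ every image of the group in the Cremona group of complex projective $n$-space has order at most two.
\end{abstract}

\maketitle

\section{Introduction}

Gromov's density model is the standard way to choose a finitely presented group at random \cite{Gromov, Ollivier}. Let $F$ be the free group on $m \ge 2$ generators, and let $S_\ell$ be the set of reduced words of length $\ell$. Given a \emph{density} $0<d<1$, choose $\lfloor |S_\ell|^d \rfloor$ words from $S_\ell$, uniformly and independently, and let $\Gamma$ be the quotient of $F$ by these relators. We write $\Gamma \sim \Gamma(m,\ell,d)$.

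The parameters $m$ and $d$ are held fixed, and an event occurs \emph{with high probability (w.h.p.)} if its probability tends to $1$ as $\ell \to \infty$. If $d<1/2$ then w.h.p.\ $\Gamma$ is infinite, torsion-free and hyperbolic, and if $d>1/2$ then w.h.p.\ it has order at most two.

\medskip

Gromov conjectured that a random group should have no smooth actions on compact manifolds; see the discussion in \cite{FS}. For linear actions in a fixed dimension, the corresponding statement was proved by Kozma and Lubotzky \cite{KL}.

\begin{klt}
Let $r \ge 1$ and $d>0$ be fixed, and $\Gamma \sim \Gamma(m,\ell,d)$. Then w.h.p., for every field $\Bbbk$, every homomorphism $\Gamma \to \GL_r(\Bbbk)$ has image of order at most two.
\end{klt}

We consider the problem for algebraic varieties. A \emph{variety} is reduced, irreducible and projective, over an algebraically closed field of any characteristic. A \emph{birational action} of $\Gamma$ on a variety $X$ is a homomorphism to the group $\Bir(X)$ of birational transformations, and the action is \emph{finite} if its image is. The main example is the Cremona group $\Bir(\PP^n)$, which contains $\GL_n$ and all polynomial automorphisms of affine $n$-space.

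The proof in \cite{KL} relies on the fact that the representations of $F$ in dimension $r$ form one algebraic family. Birational actions do not, since there is no bound on the degrees of the transformations or on the complexity of $X$. Our main result is the following.

\begin{theorem} \label{thm:main}
Let $n \ge 2$ and $0<d<1/2$ be fixed, and $\Gamma \sim \Gamma(m,\ell,d)$.
\begin{enumerate}
\item If
$$ d > \frac12 - \frac{1}{2n},$$
then w.h.p.\ every birational action of $\Gamma$ on every variety of dimension at most $n$ is finite,
\item and if
$$ d < \frac16,$$
then w.h.p.\ $\Gamma$ has an infinite birational action on a complex surface.
\end{enumerate}
\end{theorem}

In part (1), a single event covers all fields and all varieties. Part (2) is a short consequence of known cubulation theorems. It shows that, unlike in the linear case, some hypothesis on the density is needed. We do not determine what happens between the two ranges.

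\medskip

One step of the proof works at every density. If $H$ is an ample divisor on an $n$-dimensional variety $X$, then the \emph{degree} of $f \in \Bir(X)$ is $\deg_H f = H^{n-1}\cdot f^*H$, and its first \emph{dynamical degree} is
$$\lambda_1(f) = \lim_{j \to \infty} (\deg_H f^j)^{1/j}.$$
The limit exists and does not depend on $H$; see for example \cite{Dang}.

\begin{theorem} \label{thm:slow}
Let $n \ge 2$ and $0<d<1/2$ be fixed, and $\Gamma \sim \Gamma(m,\ell,d)$. There is a constant $c = c(m,n,d)$ such that w.h.p., in every birational action of $\Gamma$ on an $n$-dimensional variety, every word $g$ satisfies
$$\lambda_1(g) \le \exp\left( c\,|g|/\ell \right).$$
\end{theorem}

Theorem \ref{thm:main} has the following consequences. The second is the birational counterpart of Gromov's conjecture, for varieties of any fixed dimension.

\begin{corollary} \label{cor:cremona}
\begin{enumerate}
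\item Let $n \ge 2$ and $\frac12 - \frac1{2n} < d < \frac12$ be fixed, and $\Gamma \sim \Gamma(m,\ell,d)$. Then w.h.p.\ every homomorphism $\Gamma \to \Bir(\PP^n_{\C})$ has image of order at most two.
\item There is a function $d(\ell) \to 1/2$ such that $\Gamma \sim \Gamma(m,\ell,d(\ell))$ is w.h.p.\ infinite, torsion-free and hyperbolic, and for every fixed $n$ it w.h.p.\ has no infinite birational action in dimension at most $n$.
\end{enumerate}
\end{corollary}

\subsection{Earlier work}

Most earlier obstructions to birational actions of such groups come from Kazhdan's property~(T). \.Zuk \cite{Zuk} showed that random groups have property~(T) above density $1/3$, and Oppenheim \cite{Oppenheim} recently improved this to $1/4$, which is the threshold. On complex surfaces, property~(T) is very restrictive.

\begin{theorem} \label{thm:cantat} (Cantat \cite{Cantat})
An infinite countable group of birational transformations of a complex projective surface which has property~(T) is birationally conjugate to a subgroup of $\PGL_3(\C)$.
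\end{theorem}

So for complex surfaces, part (1) of Theorem \ref{thm:main} can be deduced from \cite{Cantat, KL, Oppenheim}. Nothing like Theorem \ref{thm:cantat} holds for $n \ge 3$. The group $\SL_3(\Z)$ acts on $\PP^3$ by monomial maps with exponentially growing degrees, and Caprace and Kassabov \cite{CK} constructed Kazhdan groups of polynomial automorphisms in three variables with arbitrarily large alternating quotients.

In higher dimensions, Cantat and Xie \cite{CX} used $p$-adic methods to constrain birational actions of Kazhdan groups and of arithmetic lattices. The following statement holds in every characteristic; see also \cite{LU}.

\begin{theorem} \label{thm:cornulier} (Cornulier \cite{Cornulier})
If a group has property~(T) and has no nontrivial finite quotient, then all of its birational actions are trivial.
\end{theorem}

Fisher and Silberman \cite{FS} also use the absence of finite quotients, in their work on volume-preserving smooth actions. A hyperbolic group that is not residually finite has recently been announced \cite{OpenAI}, but as far as we know it remains open whether the groups in part (1) of Theorem \ref{thm:main} are residually finite. Our proof needs no information about their finite quotients.

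\medskip

The proof has two stages. In the first we show that if degrees grow quickly, then they grow along some relator, which is impossible. This is a version for intersection numbers of the avalanche principle of Goldstein and Schlag \cite{GS}. The inequality behind it, Lemma \ref{lem:three}, is a variant of the recursive inequalities that Xie \cite{Xie} proved for the iterates of one map.

In the second stage we average a divisor class over the group to make it more nearly invariant. As in Oppenheim's work \cite{Oppenheim}, we cut relators into four pieces and use the graphs formed by adjacent pieces. We need a spectral gap in the link of every set of at most $n-2$ vertices of these graphs, as in Garland's method \cite{Garland}. We obtain it by a union bound over links, as Kahle \cite{Kahle} does for random flag complexes. Lemmas \ref{lem:delta}(3) and \ref{lem:holder} are numerical versions of estimates from pluripotential theory; see Theorem 1.8 in \cite{BBEGZ}, and \cite{BJ}.

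\medskip

Section \ref{sec:prelim} collects inequalities for intersection numbers. Theorem \ref{thm:slow} is proved in Section \ref{sec:slow}, and the two parts of Theorem \ref{thm:main} in Sections \ref{sec:finite} and \ref{sec:infinite}. Section \ref{sec:comments} discusses what remains open.

\section{Preliminary calculations for intersection numbers} \label{sec:prelim}

Let $X$ be a variety of dimension $n \ge 2$. Let $\NS$ be the direct limit, under pullback, of the spaces $N^1(Y)_\R$ of numerical classes of Cartier divisors, over all birational morphisms $Y \to X$ of varieties. Nefness and intersection numbers are unchanged by such pullbacks, so they are defined on $\NS$. The group $\Bir(X)$ acts linearly on $\NS$ by $gA = (g^{-1})^*A$, and it preserves both. Any finitely many classes are defined on a common $Y$, so the two theorems below apply to $\NS$.

\begin{hit}
Let $\Omega$ be a product of $n-2$ nef classes, and let $B$ be nef with $B^2\Omega>0$. Then the quadratic form
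\begin{equation} \label{eq:hodge}
Q(\alpha) = \frac{(\alpha B\, \Omega)^2}{B^2\Omega} - \alpha^2\Omega
\end{equation}
is positive semidefinite on $\NS$. Moreover, any nef classes $A_1,\dots,A_n$ satisfy the Khovanskii--Teissier inequality
\begin{equation} \label{eq:KT}
A_1 \cdots A_n \ge (A_1^n)^{1/n} \cdots (A_n^n)^{1/n}.
\end{equation}
\end{hit}

The first statement reduces to the case of surfaces by approximating the factors of $\Omega$ by ample rational classes and applying Bertini's theorem. Both hold in every characteristic; see Section 1.6 of \cite{Lazarsfeld}. The next result is Theorem 3.5 in \cite{JL}, extended to real classes by continuity. It is trivial for $k=0$ and $k=n$.

\begin{rkt}[Jiang--Li]
If $A$, $B_1,\dots,B_k$ and $C_1,\dots,C_{n-k}$ are nef, then
\begin{equation} \label{eq:RKT}
(A^n)\,(B_1\cdots B_k\, C_1\cdots C_{n-k}) \le \binom nk (B_1\cdots B_k\, A^{n-k})\,(A^k\, C_1\cdots C_{n-k}).
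\end{equation}
\end{rkt}

A \emph{polarization} is a nef class $A$ with $A^n>0$. Write $A \preceq B$ if $B-A$ has nonnegative intersection with every product of $n-1$ nef classes. The case $k=1$ of \eqref{eq:RKT} is the numerical form of Siu's inequality: if $A$ is a polarization and $B$ is nef, then
\begin{equation} \label{eq:siu}
B \preceq n\, \frac{B A^{n-1}}{A^n}\, A .
\end{equation}

\subsection{Mixed degrees}

For polarizations $A,B$ and $0 \le k \le n$, set
$$\delta_k(A,B) = \log \frac{A^{n-k}B^k}{(A^n)^{(n-k)/n}\,(B^n)^{k/n}}.$$
This is unchanged by rescaling $A$ or $B$, and by applying the same element of $\Bir(X)$ to both. We write $\delta = \delta_1$, and $\sigma_k = \delta_k - \delta_{k-1}$ for $1 \le k \le n$.

\begin{lemma} \label{lem:delta}
Let $A,B,C$ be polarizations.
\begin{enumerate}
\item The sequence $\delta_k(A,B)$ is concave in $k$ and vanishes for $k=0$ and $k=n$. In particular $0 \le \delta_k \le k\delta$, and $\delta(B,A) \le (n-1)\,\delta(A,B)$.
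\item $\delta_k(A,C) \le \delta_k(A,B) + \delta_k(B,C) + n$.
\item $\delta(A,C) \le 2n^2 \left( \delta(A,B) + \delta(B,C) \right)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $A^n=B^n=C^n=1$. Concavity follows from \eqref{eq:hodge} with $\Omega = A^{n-k-1}B^{k-1}$, and $\delta(B,A) = \delta_{n-1}(A,B)$. This gives (1). Part (2) follows from \eqref{eq:RKT}, since $\binom nk \le e^n$.

For (3), let $x = AB^{n-1} \ge 1$ and $y = CB^{n-1} \ge 1$, and take $\Omega = B^{n-2}$. By \eqref{eq:KT} we have $Q(A) \le x^2-1$ and $Q(C) \le y^2-1$. The Cauchy--Schwarz inequality for $Q$ gives
$$ACB^{n-2} \le xy + \sqrt{(x^2-1)(y^2-1)} \le 2xy-1 \le (xy)^2.$$
The sequence $\log (CA^kB^{n-1-k})$ is concave in $k$ and nonnegative at $k=0$. So
$$\delta(A,C) \le (n-1)\log(ACB^{n-2}) \le 2(n-1)\left(\delta(B,A)+\delta(B,C)\right),$$
and (3) follows from (1).
\end{proof}

When the inequality in part (2) is nearly an equality, the middle class is controlled by the outer two.

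\begin{lemma} \label{lem:three}
Let $A,B,C$ be polarizations with $A^n=B^n=C^n=1$, let $1 \le k \le n-1$, and set $L = \delta_k(A,B)+\delta_k(B,C)-\delta_k(A,C)$. Then
$$B \preceq 4^n e^{L} \left( e^{\sigma_{k+1}(A,B)} A + e^{-\sigma_k(B,C)} C \right).$$
\end{lemma}

\begin{proof}
Let $y = e^{\sigma_{k+1}(A,B)}$, $x = e^{-\sigma_k(B,C)}$, and $Z = yA+xC$. By concavity, each of the sequences $x^i\,(B^{n-i}C^i)$ and $y^{n-i}\,(A^{n-i}B^i)$ attains its maximum at $i=k$. By \eqref{eq:RKT}, for $0 \le i \le n-1$,
$$C^iA^{n-1-i}B \le \binom ni (B^{n-i}C^i)\,(A^{n-1-i}B^{i+1}).$$
Therefore
\begin{align*}
BZ^{n-1} &\le \sum_{i=0}^{n-1} \binom{n-1}{i}\binom ni\, x^i (B^{n-i}C^i)\; y^{n-1-i}(A^{n-1-i}B^{i+1})\\
&\le 4^n x^k y^{n-k} e^{\delta_k(A,B)+\delta_k(B,C)}.
\end{align*}
On the other hand, $Z^n \ge \binom nk x^ky^{n-k}e^{\delta_k(A,C)}$, and $\binom nk \ge n$. Now apply \eqref{eq:siu} to $B$ and $Z$.
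\end{proof}

\subsection{Classes with nearly equal intersection numbers}

Call a convex set $\CC$ of nef classes \emph{$\eta$-small} if every product of $n$ of its members lies in $[1,1+\eta]$. For $\alpha \in \NS$, set
$$\|\alpha\|_\CC = \sup \left\{ |\alpha\, C_1\cdots C_{n-1}| : C_i \in \CC \right\}.$$
If $A,B \in \CC$ then $\|A-B\|_\CC \le \eta$. If $B$, $C$ and the factors of $\Omega$ lie in $\CC$, then the form \eqref{eq:hodge} satisfies
\begin{equation} \label{eq:Qsmall}
Q(C) \le (1+\eta)^2-1 = \eta(2+\eta).
\end{equation}

\begin{lemma} \label{lem:holder}
Let $\CC$ be $\eta$-small, and let $A,B \in \CC$. If $|(A-B)A^jB^{n-1-j}| \le \theta\eta$ for $0 \le j \le n-1$, then
$$\|A-B\|_\CC \le (3+2\eta)^2\, \theta^{2^{1-n}}\, \eta.$$
\end{lemma}

\begin{proof}
We may assume that $\eta>0$. Let $\alpha = A-B$. Let $M_j \le \eta$ be the supremum of $|\alpha\, C_1\cdots C_{n-1}|$ over those choices of $C_i \in \CC$ for which at most $j$ factors lie outside $\{A,B\}$.

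Let $\Omega$ be a product of $n-2$ members of $\CC$, at most $j$ of them outside $\{A,B\}$. Then $|\alpha B\,\Omega| \le M_j$ and $|\alpha^2\Omega| \le 2M_j$, so $Q(\alpha) \le (2+\eta)M_j$. For $C \in \CC$, the Cauchy--Schwarz inequality and \eqref{eq:Qsmall} give
$$|\alpha\, C\,\Omega| \le (1+\eta)M_j + \sqrt{Q(\alpha)Q(C)} \le (3+2\eta)\sqrt{\eta M_j}.$$
Hence $M_{j+1}/\eta \le (3+2\eta)\sqrt{M_j/\eta}$. Since $M_0/\eta \le \theta$, iterating $n-1$ times proves the lemma.
\end{proof}

\subsection{The growth exponent}

Suppose that the free group $F$ acts birationally on $X$, and let $D$ be a polarization. By Lemma \ref{lem:delta}(2), the sequence $\max_{g \in S_t} \delta(D,gD)+n$ is subadditive in $t$. So the \emph{growth exponent}
\begin{equation} \label{eq:lambda}
\lambda = \lim_{t \to \infty} \frac1t \max_{g \in S_t} \delta(D,gD) = \inf_{t \ge 1} \frac1t \left( \max_{g \in S_t} \delta(D,gD) + n \right)
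\end{equation}
exists. Changing $D$ changes $\delta(D,gD)$ by a bounded amount, so $\lambda$ does not depend on $D$. Every word $g$ satisfies $\log \lambda_1(g) \le \lambda |g|$. We say that the action has \emph{bounded degree} if $\delta(D,gD)$ is bounded as $g$ ranges over $F$.

The next lemma is an analogue of the Rota--Strang construction of a nearly extremal norm for a set of matrices \cite{RS}. Its point is that the additive constant depends only on $n$.

\begin{lemma} \label{lem:extremal}
For every $\Lambda>\lambda$ there is a polarization $D$ such that
$$\delta(D,gD) \le \Lambda |g| + n \quad \text{for all } g \in F.$$
\end{lemma}

\begin{proof}
Let $H$ be ample, and let $\mathcal{A} = \{ e^{-\Lambda|g|}\, gH : g \in F\}$. The members of $\mathcal{A}$ have bounded intersection with $H^{n-1}$. So by \eqref{eq:siu}, the supremum $M$ of all products of $n$ members of $\mathcal{A}$ is finite. Choose $A_1,\dots,A_n \in \mathcal{A}$ with $A_1\cdots A_n \ge M/2$, and let $D = A_1+\dots+A_n$. Then $D^n \ge n!\,M/2$.

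Each class $e^{-\Lambda|g|}gA_i$ is a member of $\mathcal{A}$ multiplied by a scalar in $(0,1]$. Hence $D^{n-1}\cdot gD \le n^n M e^{\Lambda|g|}$. The lemma follows since $2n^n/n! \le e^n$.
\end{proof}

\section{Slow growth of degrees} \label{sec:slow}

In this section we prove the following form of Theorem \ref{thm:slow}.

\begin{proposition} \label{prop:slow}
Let $n \ge 2$ and $0<d<1/2$. There is a constant $c = c(m,n,d)>0$ such that w.h.p.\ every birational action of $\Gamma$ on an $n$-dimensional variety has growth exponent $\lambda \le c/\ell$.
\end{proposition}

Set $q = 2m-1$, so that $q^t \le |S_t| \le q^{t+1}$. Fix two distinct generators $a$ and $b$, and let $W_t$ be the set of words in $S_t$ that begin and end with $a$. Concatenations of such words are reduced, and $q^{t-3} \le |W_t| \le q^t$ for $t \ge 3$.

\subsection{Relators with prescribed blocks}

\begin{lemma} \label{lem:relators}
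Fix $\rho,\kappa_0 \in (0,1)$. Then w.h.p.\ the following holds for every integer $K$ with $\kappa_0\ell \le K \le d\ell/8$, every reduced word $g$ with $|g| \le d\ell/4$, and every directed graph, with loops allowed, whose vertex set is a nonempty subset of $W_K$ and whose out-degrees are all at least $\rho|W_K|$. There is a relator
$$x_1 x_2\cdots x_j\, z\, g$$
in which $x_1,\dots,x_j$ is a directed walk and $|z| \le K$.
\end{lemma}

\begin{proof}
Fix $K$, $g$ and the graph. Let $j = \lfloor (\ell-|g|-1)/K \rfloor$, so that $1 \le j \le 1/\kappa_0$. Since there are at least four letters, we can choose a word $z$ of length $\ell-|g|-jK \in [1,K]$ such that $azg$ is reduced. There are at least $(\rho q^{K-3})^j$ walks with $j$ vertices, and they give distinct words $x_1\cdots x_jzg \in S_\ell$. So a random relator has this form with probability at least
$$(\rho q^{-3})^{1/\kappa_0}\, q^{jK-\ell-1} \ge c_1\, q^{-3d\ell/8},$$
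where $c_1>0$ is a constant. The probability that no relator has this form is at most $\exp(-c_1q^{5d\ell/8}/2)$.

There are at most $\ell$ choices for $K$, at most $q^\ell$ for $g$, and at most $2^{q^{2K}} \le 2^{q^{d\ell/4}}$ for the graph. A union bound completes the proof.
\end{proof}

\subsection{Growth along a relator}

\begin{proof}[Proof of Proposition \ref{prop:slow} and Theorem \ref{thm:slow}]
Set
$$\kappa = \frac{d}{100n}, \qquad J = \left\lceil \frac{2^{15}n^5q^7}{d} \right\rceil, \qquad K_0 = \lfloor 2^{-J}\kappa\ell \rfloor.$$
Assume that $\ell$ is large and that the conclusion of Lemma \ref{lem:relators} holds with $\rho = 1/(4n)$ and $\kappa_0 = 2^{-J-1}\kappa$. It suffices to show that no action satisfies
\begin{equation} \label{eq:big}
\lambda K_0 \ge 256n^2/d.
\end{equation}

Suppose that one does. Take $D$ from Lemma \ref{lem:extremal} with $\Lambda = 2\lambda$, and rescale it so that $D^n=1$. Abbreviate $\delta_k(D,gD)$ to $\delta_k(g)$, and similarly for $\delta$ and $\sigma_k$. These numbers depend only on the image of $g$ in $\Gamma$. For $K \ge K_0$ we have $\lambda K \ge n$, so
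\begin{equation} \label{eq:short}
\delta(g) \le 3\lambda K \quad \text{whenever } |g| \le K.
\end{equation}

\medskip
\noindent {\it Step I: choosing the length of the blocks.}

For words $x,y$ let
$$\loss(x,y) = \sum_{k=1}^{n-1} \left( \delta_k(x)+\delta_k(y)+n-\delta_k(xy) \right).$$
Every summand is nonnegative, by Lemma \ref{lem:delta}(2). Let
$$f(K) = \frac1K\, \E_{x \in S_K} \sum_{k=1}^{n-1} \left( \delta_k(x)+n \right).$$
Both halves $x,y$ of a uniform word in $S_{2K}$ are uniform in $S_K$, so the mean of $\loss(x,y)$ over $S_{2K}$ is $2K(f(K)-f(2K))$. Now $f \ge 0$, and $f(K_0) \le 2n^2\lambda$ by \eqref{eq:short}. So there is some $K \in \{K_0,2K_0,\dots,2^{J-1}K_0\}$ for which this mean is at most $4n^2\lambda K/J$.

Fix this $K$, which satisfies $\kappa_0 \ell \le K \le \kappa\ell$, and set
$$w = \frac{d\lambda K}{16n}.$$
By \eqref{eq:big}, $w \ge 16n$. Call a pair $(x,y) \in W_K \times W_K$ \emph{bad} if $\loss(x,y)>w/8$. The products $xy$ with $x,y \in W_K$ make up a proportion at least $q^{-7}$ of $S_{2K}$. So by Markov's inequality, the number of bad pairs is at most
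\begin{equation} \label{eq:bad}
\frac{512\,n^3q^7}{dJ}\,|W_K|^2 \le \frac{|W_K|^2}{64n^2}.
\end{equation}

\medskip
\noindent {\it Step II: at least half of the words $x \in W_K$ satisfy $\delta(x) \ge nw$.}

Otherwise, apply Lemma \ref{lem:relators} to the complete directed graph, with loops, on the words $x\in W_K$ with $\delta(x)<nw$. Every reduced word $g$ of length $\tau = \lfloor d\ell/4 \rfloor$ then occurs in a relator $x_1\cdots x_jzg^{-1}$, so $g = x_1\cdots x_jz$ in $\Gamma$. By Lemma \ref{lem:delta}(2) and \eqref{eq:short},
$$\delta(g)+n \le \frac{\ell}{K}(nw+n) + 4\lambda K \le \left( \frac d8 + 4\kappa \right)\lambda\ell < \lambda\tau.$$
This contradicts \eqref{eq:lambda}.

\medskip
\noindent {\it Step III: a graph of compatible blocks.}

Suppose that $\delta(x) \ge nw$. Then $\sigma_1(x) \ge nw$ and $\sigma_n(x) \le 0$, so there is a smallest index $k \le n-1$ with $\sigma_k(x)-\sigma_{k+1}(x) \ge w$. For this index,
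\begin{equation} \label{eq:gap}
\sigma_k(x) \ge 2w \quad \text{and} \quad \sigma_k(x)-\sigma_{k+1}(x) \ge w.
\end{equation}
By Step II, there are one index $k$ and a set $T \subseteq W_K$ with $|T| \ge |W_K|/(2n)$ such that \eqref{eq:gap} holds for all $x \in T$.

By \eqref{eq:bad} there are at most $|T|^2/16$ bad pairs. Delete from $T$ every $x$ for which $(x,y)$ is bad for more than $|T|/4$ choices of $y \in T$. This removes at most $|T|/4$ words. On the remaining words, draw an edge from $x$ to $y$ whenever $(x,y)$ is not bad. All out-degrees are at least $|T|/2 \ge |W_K|/(4n)$.

\medskip
\noindent {\it Step IV: the contradiction.}

By Lemma \ref{lem:relators}, with $g$ the empty word, there is a relator $x_1\cdots x_jz$ in which $x_1,\dots,x_j$ is a walk in this graph and $|z| \le K$. Let $D_i = x_1\cdots x_iD$ and $r_i = D^{n-1}\cdot D_i$, so that $r_0=1$. Apply Lemma \ref{lem:three} to $D_{i-1},D_i,D_{i+1}$. Here $L \le w/8$, and $4^ne^{w/8} \le \frac12e^{w/4}$ since $w \ge 16n$. Intersecting with $D^{n-1}$ gives
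\begin{equation} \label{eq:rec}
r_i \le \tfrac12\, e^{w/4} \left( e^{\sigma_{k+1}(x_i)}\, r_{i-1} + e^{-\sigma_k(x_{i+1})}\, r_{i+1} \right) \qquad (1 \le i<j).
\end{equation}

We claim that
$$r_i \ge e^{\sigma_k(x_i)-w/4}\, r_{i-1} \qquad (1 \le i \le j).$$
For $i=1$ this holds because $r_1 = e^{\sigma_1(x_1)}$. If it holds for $i$, then by \eqref{eq:gap} the first term on the right of \eqref{eq:rec} contributes at most $r_i/2$. So the second contributes at least $r_i/2$, which is the claim for $i+1$.

It follows that $\delta(x_1\cdots x_j) = \log r_j \ge jw$. Since $j \ge \ell/(2K)$, and $x_1\cdots x_j = z^{-1}$ in $\Gamma$, we obtain
$$\frac{d\lambda\ell}{32n} \le jw \le \delta(z^{-1}) \le 3\lambda K \le \frac{3d\lambda\ell}{100n},$$
which is false.
\end{proof}

\section{Bounded degrees and finite actions} \label{sec:finite}

Here we prove part (1) of Theorem \ref{thm:main}. Throughout the section, $n \ge 2$ and $\frac12-\frac1{2n}<d<\frac12$. By Proposition \ref{prop:slow} and Lemma \ref{lem:extremal}, some polarization is moved only a bounded amount by all words of length at most $2\ell$. We will use the relators to replace it by one that is moved much less, and then iterate.

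\subsection{Expanding links}

Consider a bipartite graph with parts $U$ and $V$. For $\tau \subseteq V$, let $U_\tau$ be the set of vertices of $U$ adjacent to every vertex of $\tau$. The \emph{link} of $\tau$ is the graph induced on $U_\tau$ and $V \setminus \tau$. We write $\E_{v \sim u}$ for the average over the neighbors of $u$.

Let $0<\epsilon \le 1/2$. We say that the graph has \emph{$\epsilon$-expanding links} if
\begin{enumerate}
\item the degrees of the vertices in $U$ all lie in $[(1-\epsilon)\Delta_0,(1+\epsilon)\Delta_0]$ for some $\Delta_0>0$, and
\item whenever $|\tau| \le n-2$, the set $U_\tau$ is nonempty, and every map $\phi$ from $V$ to the unit ball of a Euclidean space satisfies
$$\E_{u \in U_\tau} \left\| \E_{v \sim u}\, \phi(v) - \E_{v \in V}\, \phi(v) \right\|^2 \le \epsilon^2.$$
\end{enumerate}

We use the following special case of Theorem 1.6 in \cite{Tropp}.

\begin{mbi}
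Let $M$ be an $r_1 \times r_2$ matrix with independent entries of mean zero, absolute value at most $1$, and variance at most $p$. Then for $x > 0$, its operator norm satisfies
$$\prob\left( \|M\| \ge x \right) \le (r_1+r_2) \exp\left( - \frac{x^2/2}{p\max(r_1,r_2)+x/3} \right).$$
\end{mbi}

\begin{lemma} \label{lem:links}
Let $c_0>0$ be fixed and $|U|,|V| \le q^\ell$. Join each pair in $U \times V$ independently with probability $p$. If
$$p|V| \ge e^{c_0\ell} \quad \text{and} \quad p^{n-1}|U| \ge e^{c_0\ell},$$
then w.h.p.\ the graph has $\epsilon$-expanding links, where $\epsilon = e^{-c_0\ell/5}$.
\end{lemma}

\begin{proof}
Let $\Delta = e^{c_0\ell}$. There are only $e^{O(\ell)}$ vertices and sets $\tau$ with $|\tau| \le n-2$. So by Chernoff bounds, w.h.p.\ condition (1) holds with $\Delta_0 = p|V|$, and $p|U_\tau| \ge \Delta/2$ for every such $\tau$.

Fix $\tau$, and condition on the edges meeting $\tau$, assuming that $p|U_\tau| \ge \Delta/2$. The matrix $M_{uv} = \mathbf{1}_{u \sim v}-p$, indexed by $u \in U_\tau$ and $v \notin \tau$, still has independent entries of mean zero. By the matrix Bernstein inequality,
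\begin{equation} \label{eq:norm}
\|M\| \le \Delta^{-1/4}\, p\sqrt{|U_\tau||V|}
\end{equation}
except with probability at most $2q^\ell\exp(-\Delta^{1/2}/6)$. So w.h.p.\ \eqref{eq:norm} holds for every $\tau$.

Given $\phi$, let $\psi = \phi-\E_{v \in V}\phi(v)$. Then $\psi$ has sum zero and $\|\psi(v)\| \le 2$. For $u \in U_\tau$,
$$\sum_{v \sim u}\psi(v) = \sum_{v \notin \tau} M_{uv}\psi(v) + (1-p)\sum_{v \in \tau}\psi(v).$$
By \eqref{eq:norm}, the root mean square over $U_\tau$ of the right side is at most $2\Delta^{-1/4}p|V|+2n$. Every degree is at least $p|V|/2$, so the root mean square of $\E_{v\sim u}\psi(v)$ is at most $4\Delta^{-1/4}+4n/\Delta$. This is less than $\epsilon$ for large $\ell$.
\end{proof}

The seminorm $\|\cdot\|_\CC$ need not be Euclidean, so we cannot apply the spectral gap of the graph to it directly. Instead we use a different Hodge form on each link.

\begin{lemma} \label{lem:sample}
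Let $\CC$ be $\eta$-small with $\eta \le \eta_0$, and suppose that a bipartite graph on $U$ and $V$ has $\epsilon$-expanding links. Given classes $A_v \in \CC$ for $v \in V$, let $B = \E_{v \in V}A_v$ and $B_u = \E_{v \sim u}A_v$. Then
$$\E_{u \in U}\, \|B_u-B\|_\CC = O\left( \epsilon^{2^{1-n}}\eta \right),$$
where the implied constant depends only on $n$ and $\eta_0$.
\end{lemma}

\begin{proof}
Let $\alpha_u = B_u-B$, and fix $0 \le j \le n-2$. Choose $u \in U$ uniformly, and then choose neighbors $v_1,\dots,v_j$ of $u$ uniformly and independently. Set
$$\Omega = A_{v_1}\cdots A_{v_j}B^{n-2-j},$$
and let $Q$ be the form \eqref{eq:hodge} for $B$ and $\Omega$.

Condition on $v_1,\dots,v_j$, and let $\tau = \{v_1,\dots,v_j\}$. This fixes $\Omega$ and $Q$. The conditional law of $u$ is proportional to $(\deg u)^{-j}$ on $U_\tau$, so it is at most $3^n$ times the uniform law. We apply condition (2) twice. The first map is $v \mapsto (A_v-B)B\,\Omega$, which takes values in $[-\eta,\eta]$. The second is $v \mapsto A_v$, with the Euclidean seminorm $\sqrt Q$, which is bounded by \eqref{eq:Qsmall}. After removing the conditioning, we get
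\begin{equation} \label{eq:two}
\E\, (\alpha_u B\,\Omega)^2 \le 3^n\epsilon^2\eta^2 \quad \text{and} \quad \E\, Q(\alpha_u) \le 3^n\epsilon^2\eta(2+\eta).
\end{equation}

If we condition on $u$ instead, then the mean of $\Omega$ is $B_u^jB^{n-2-j}$. So the first bound in \eqref{eq:two} gives
\begin{equation} \label{eq:mixed}
\E\, |\alpha_u B_u^jB^{n-1-j}| = O(\epsilon\eta)
\end{equation}
for $0 \le j \le n-2$. Since $|\alpha_u^2\Omega| \le (\alpha_uB\,\Omega)^2+Q(\alpha_u)$, the case $j=n-2$ of \eqref{eq:two} also gives $\E\,|\alpha_u^2B_u^{n-2}| = O(\epsilon^2\eta)$. Now
$$\alpha_uB_u^{n-1} = \alpha_uB_u^{n-2}B+\alpha_u^2B_u^{n-2},$$
so \eqref{eq:mixed} holds for $j=n-1$ as well. To finish, apply Lemma \ref{lem:holder} to $B_u$ and $B$, and average over $u$ using Jensen's inequality.
\end{proof}

\subsection{Cutting relators into four pieces}

The hypothesis on $d$ says precisely that we can fix a number $\beta$ with
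\begin{equation} \label{eq:beta}
(n-1)\left( \tfrac12-d \right) < \beta < d.
\end{equation}
Let $t = \lfloor \beta\ell \rfloor$, and write $\ell-3-2t = t_1+t_2$ with $|t_1-t_2| \le 1$. Set $U = W_t$ and $V_i = W_{t_i}$. Call a reduced word $g$ \emph{admissible} if it has length two and does not end with $a^{-1}$. For admissible $g$, and for $u_i \in U$ and $v_i \in V_i$, the word
\begin{equation} \label{eq:four}
g\, u_1v_1\, b\, (u_2v_2)^{-1}
\end{equation}
is reduced of length $\ell$.

\begin{lemma} \label{lem:four}
There is a constant $c_2>0$ such that w.h.p.\ the following holds, with $\epsilon = e^{-c_2\ell}$. For each admissible $g$ there is a nonempty list $R_g$ of relators of the form \eqref{eq:four} such that, for $i=1,2$,
\begin{enumerate}
\item the pairs $(u_i,v_i)$ occurring in $R_g$ form a bipartite graph on $U$ and $V_i$ with $\epsilon$-expanding links, and
\item for a uniform member of $R_g$, the law of $(u_i,v_i)$ is within total variation distance $3\epsilon$ of the law of a uniform vertex of $U$ followed by a uniform neighbor.
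\end{enumerate}
\end{lemma}

\begin{proof}
View the $N = \lfloor |S_\ell|^d \rfloor$ relators as the beginning of an infinite sequence of independent uniform words. Let $N'$ be an independent Poisson variable of mean $N/2$, and let $R_g$ list the words of the form \eqref{eq:four} among the first $N'$ terms. W.h.p.\ $N' \le N$, so these words are relators.

Fix $g$ and $i$. The numbers of occurrences of the different pairs $(u_i,v_i)$ in $R_g$ are independent Poisson variables, with common mean
$$\mu = \frac{N\,|U|\,|V_{3-i}|}{2|S_\ell|} = \Theta\left( q^{-(1/2-d)\ell} \right).$$
So pairs occur independently with probability $p = 1-e^{-\mu} = \Theta(\mu)$. We have
$$p|V_i| = \Theta\left( q^{(d-\beta)\ell} \right) \quad \text{and} \quad p^{n-1}|U| = \Theta\left( q^{(\beta-(n-1)(1/2-d))\ell} \right).$$
Both grow exponentially by \eqref{eq:beta}, so (1) follows from Lemma \ref{lem:links}.

W.h.p.\ $|R_g| \ge \mu|U||V_i|/2$. The amount by which $|R_g|$ exceeds the number of edges has expectation at most $\mu^2|U||V_i|/2$, so by Markov's inequality it is w.h.p.\ at most $\mu^{1/2}|R_g|$. The law of $(u_i,v_i)$ is then within $\mu^{1/2}$ of the uniform law on edges. By the condition on degrees, the uniform law on edges is within $2\epsilon$ of the law described in (2). Decreasing $c_2$ so that $\mu^{1/2} \le \epsilon$ completes the proof.
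\end{proof}

\subsection{Contraction}

Given a birational action of $\Gamma$ and a polarization $D$, define the \emph{displacement}
$$\vartheta(D) = \max_{|g| \le 2\ell} \delta(D,gD).$$

\begin{lemma} \label{lem:contract}
Fix $\vartheta_0>0$. Then w.h.p., for every birational action of $\Gamma$ on an $n$-dimensional variety and every polarization $D$ with $\vartheta(D) \le \vartheta_0$, there is a polarization $D'$ such that
$$\delta(D,D') \le \vartheta(D) \quad \text{and} \quad \vartheta(D') \le \frac{\vartheta(D)}{4n^2}.$$
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma \ref{lem:four}. Implied constants below depend only on $n$ and $\vartheta_0$. Normalize so that $D^n=1$, and write $\vartheta = \vartheta(D)$. Let $\CC_r$ be the convex hull of $\{gD : |g| \le r\}$, and write $\|\cdot\|_r$ for $\|\cdot\|_{\CC_r}$. Since intersection numbers are invariant,
\begin{equation} \label{eq:shift}
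\|g\alpha\|_r \le \|\alpha\|_{r+|g|}.
\end{equation}

We first check that $\CC_{2\ell}$ is $\eta$-small with $\eta = O(\vartheta)$. By \eqref{eq:KT}, every product of $n$ translates of $D$ is at least $1$. Suppose that $|g_i| \le 2\ell$, and let $A = (g_1D+\dots+g_nD)/n$. Then \eqref{eq:KT} also gives $A^n \le (AD^{n-1})^n \le e^{n\vartheta}$. Expanding $A^n$, we find that
$$\frac{n!}{n^n}\left( (g_1D)\cdots(g_nD)-1 \right) \le A^n-1 \le e^{n\vartheta}-1 = O(\vartheta),$$
as required.

Now define
$$\xi = \E_{u \in U}\,\E_{v \in V_1}\, uvbD \quad \text{and} \quad \zeta = \E_{u \in U}\,\E_{v \in V_2}\, uvD.$$
For admissible $g$, let $\xi_g$ and $\zeta_g$ be the averages of $u_1v_1bD$ and of $u_2v_2D$ over the list $R_g$. The words \eqref{eq:four} in $R_g$ are trivial in $\Gamma$, so
$$g\,\xi_g = \zeta_g.$$
Apply Lemma \ref{lem:sample} to $\CC_{2\ell}$ and $A_v = vbD$. In its notation, $\xi = \E_u\, uB$. By part (2) of Lemma \ref{lem:four}, $\|\xi_g-\E_u\,uB_u\|_{2\ell} \le 3\epsilon\eta$. So by \eqref{eq:shift},
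$$\|\xi_g-\xi\|_\ell \le 3\epsilon\eta+\E_u\|B_u-B\|_{2\ell} \le \omega, \quad \text{where } \omega = O\left( \epsilon^{2^{1-n}}\vartheta \right).$$
In the same way $\|\zeta_g-\zeta\|_\ell \le \omega$. Hence
\begin{equation} \label{eq:close}
\|g\xi-\zeta\|_{\ell-2} \le 2\omega \quad \text{for every admissible } g.
\end{equation}

Given letters $s$ and $s'$, choose a letter $z \notin \{a^{-1},s,s'\}$. Then $s^{-1}z$ and $s'^{-1}z$ are admissible. By \eqref{eq:close} and \eqref{eq:shift}, both $s\zeta$ and $s'\zeta$ are close to $z\xi$, and
$$\|s\zeta-s'\zeta\|_{\ell-3} \le 4\omega.$$
Set $D' = (\zeta+a\zeta)/2$. For every letter $s$,
$$2(sD'-D') = (s\zeta-a\zeta)+s(a\zeta-s^{-1}\zeta),$$
so $\|sD'-D'\|_{\ell-4} \le 4\omega$.

For large $\ell$ we have $D' \in \CC_{\ell-4}$. In particular $D'^n \ge 1$ and $D^{n-1}D' \le e^\vartheta$, so $\delta(D,D') \le \vartheta$. Moreover
$$\delta(D',sD') = \log\left( 1+\frac{D'^{n-1}(sD'-D')}{D'^n} \right) \le 4\omega.$$
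Splitting words in half repeatedly and using Lemma \ref{lem:delta}(3) gives
$$\vartheta(D') \le (4n^2)^{\lceil \log_2 2\ell \rceil}\cdot 4\omega.$$
The first factor is polynomial in $\ell$ and $\epsilon$ is exponentially small, so $\vartheta(D') \le \vartheta/(4n^2)$ for large $\ell$.
\end{proof}

\begin{proposition} \label{prop:bounded}
W.h.p.\ every birational action of $\Gamma$ on an $n$-dimensional variety has bounded degree.
\end{proposition}

\begin{proof}
Let $c$ be as in Proposition \ref{prop:slow}, and set $\vartheta_0 = 4c+n$. Lemma \ref{lem:extremal}, with $\Lambda = 2c/\ell$, gives a polarization $D_0$ with $\vartheta(D_0) \le \vartheta_0$. Applying Lemma \ref{lem:contract} repeatedly, we obtain polarizations $D_1,D_2,\dots$ with
$$\delta(D_i,D_{i+1}) \le \vartheta(D_i) \le (4n^2)^{-i}\vartheta_0.$$
By Lemma \ref{lem:delta}(3), for every $j$,
$$\delta(D_0,D_j) \le \sum_{i=0}^{j-1}(2n^2)^{i+1}\,\delta(D_i,D_{i+1}) \le 4n^2\vartheta_0.$$
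Let $g$ be a word of any length. By parts (1) and (2) of Lemma \ref{lem:delta},
\begin{align*}
\delta(D_0,gD_0) &\le \delta(D_0,D_j)+\delta(D_j,gD_j)+\delta(D_j,D_0)+2n\\
&\le 4n^3\vartheta_0+2n+\delta(D_j,gD_j).
\end{align*}
Since $\vartheta(D_j) \to 0$, Lemma \ref{lem:delta}(3) shows that the last term tends to zero as $j \to \infty$ with $g$ fixed. So $\delta(D_0,gD_0) \le 4n^3\vartheta_0+2n$ for every $g$.
\end{proof}

\subsection{Algebraic groups}

The following theorem goes back to Weil \cite{Weil}. It is Theorem 2.5 in \cite{Cantat14} over $\C$, and Theorem 1.2 in \cite{Yang} in arbitrary characteristic.

\begin{wrt}
If a subgroup of $\Bir(X)$ has bounded degree, then it is conjugate, by a birational map, to a group of automorphisms of a projective variety $Y$.
\end{wrt}

\begin{proof}[Proof of part (1) of Theorem \ref{thm:main}]
Since $d>1/4$, Proposition \ref{prop:bounded} also applies to surfaces. So by Lemma \ref{lem:ruled} below, w.h.p.\ every finite-index subgroup of $\Gamma$ has finite abelianization.

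Let $\Gamma$ act on $X$, with image $\Gamma'$. After multiplying $X$ by a projective space, we may assume that $\dim X = n$. By Proposition \ref{prop:bounded} and the regularization theorem, we may view $\Gamma'$ as a group of automorphisms of a projective variety $Y$. If $H$ is very ample on $Y$, then the graph of $f \in \Gamma'$ has degree $(H+f^*H)^n$ in $Y \times Y$, and this is bounded by Lemma \ref{lem:delta}(1). Subvarieties of bounded degree have only finitely many Hilbert polynomials, so $\Gamma'$ meets only finitely many components of the automorphism group scheme of $Y$. Thus $\Gamma'$ lies in a smooth algebraic group $G$, of finite type, acting faithfully on $Y$.

Let $L$ be the largest connected linear subgroup of $G$, and let $R$ be its radical. Both are normal in $G$, and $G^0/L$ is an abelian variety by Chevalley's theorem. A torus acting faithfully on $Y$ has dimension at most $n$. So the semisimple group $L/R$ has rank at most $n$, and its dimension is bounded in terms of $n$.

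Apply the Kozma--Lubotzky theorem to the action of $\Gamma$ on the Lie algebra of $L/R$. It shows that some finite-index subgroup $\Gamma_1$ of $\Gamma'$ lies in $G^0$ and acts trivially on this Lie algebra. The commutator subgroup of $\Gamma_1$ has finite index and lies in $L$. Its image in $L/R$ is finite, since the adjoint representation of a semisimple group has finite kernel. So $\Gamma'$ is virtually solvable. All of its finite-index subgroups have finite abelianization, and therefore it is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cremona}]
By theorems of Prokhorov and Shramov \cite{PS} and Birkar \cite{Birkar}, there is a number $J_n$ such that every finite subgroup of $\Bir(\PP^n_\C)$ has an abelian subgroup of index at most $J_n$. The image $\Gamma'$ of $\Gamma$ is finite by Theorem \ref{thm:main}, so its irreducible complex representations have dimension at most $J_n$. By the Kozma--Lubotzky theorem with $r = 2J_n$, the direct sum of any two of them has image of order at most two. So all the nontrivial ones have the same kernel, of index two, and hence $|\Gamma'| \le 2$. This proves (1).

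For (2), let $d_n = \frac12-\frac1{4n}$. Choose $\ell_2<\ell_3<\cdots$ such that for $\ell \ge \ell_n$, with probability at least $1-1/n$, a group $\Gamma \sim \Gamma(m,\ell,d_n)$ is infinite, torsion-free and hyperbolic and has no infinite birational action in dimension at most $n$. Set $d(\ell) = d_n$ for $\ell_n \le \ell<\ell_{n+1}$.
\end{proof}

\section{Infinite actions} \label{sec:infinite}

It remains to prove part (2) of Theorem \ref{thm:main}, along with the lemma used above. The construction rests on the fact that every finite group acts on some curve.

\begin{lemma} \label{lem:ruled}
If a group $\Gamma$ has a finite-index subgroup that maps onto $\Z$, then $\Gamma$ has a birational action of unbounded degree on a complex ruled surface.
\end{lemma}

\begin{proof}
We may assume that the subgroup $\Gamma_0$ is normal. Let $P = \Gamma/\Gamma_0$. The Kaloujnine--Krasner embedding $\Gamma \to \Gamma_0 \wr P$, followed by the given map to $\Z$ in each coordinate, is a homomorphism $\Gamma \to \Z[P] \rtimes P$ whose image contains a nonzero element of $\Z[P]$.

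By the Riemann existence theorem, $P$ acts faithfully on a smooth connected complex projective curve $\Sigma$. Choose a point of $\Sigma$ with trivial stabilizer. Choose a rational function with a simple zero at this point, and with no zero or pole elsewhere on its orbit. The translates of this function define an equivariant homomorphism $\Z[P] \to \C(\Sigma)^\times$ that sends every nonzero element to a nonconstant function.

The group $\C(\Sigma)^\times \rtimes P$ acts birationally on $\Sigma \times \PP^1$, with $P$ acting on the first factor and a function $h$ acting by $(x,z) \mapsto (x,h(x)z)$. The $j$th iterate of this map sends the curve $z=1$ to the graph of $h^j$. So if $h$ is nonconstant, then the iterates have unbounded degree.
\end{proof}

\begin{proof}[Proof of part (2) of Theorem \ref{thm:main}]
Ollivier and Wise \cite{OW} showed that for $d<1/6$, w.h.p.\ the infinite hyperbolic group $\Gamma$ acts freely and cocompactly on a CAT(0) cube complex. By the theorems of Agol \cite{Agol} and of Haglund and Wise \cite{HW}, a finite-index subgroup of such a group embeds in a right-angled Artin group. Right-angled Artin groups are residually torsion-free nilpotent, so their nontrivial finitely generated subgroups map onto $\Z$. Lemma \ref{lem:ruled} now gives an action of unbounded degree, which is in particular infinite.
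\end{proof}

\section{Comments} \label{sec:comments}

The dimension affects the required density only through \eqref{eq:beta}, which ensures that the links of sets of $n-2$ vertices have large degrees. For $n=2$ the bound is $1/4$, the threshold for property~(T). We know of no example that forces the bound to depend on $n$.

\begin{conjecture} \label{con:quarter}
Let $n \ge 2$ and $d>1/4$ be fixed. Then w.h.p.\ every birational action of $\Gamma \sim \Gamma(m,\ell,d)$ on an $n$-dimensional variety is finite.
\end{conjecture}

Proposition \ref{prop:slow} holds in this whole range. However, slow growth and property~(T) together do not imply bounded degree. For instance, the Kazhdan group $\SL_3(\mathbb{F}_p[t])$ acts birationally on $\PP^1 \times \PP^2$ with linearly growing degrees.

\medskip

The surfaces in Section \ref{sec:infinite} are ruled over curves whose genus we do not control. For rational varieties, it may be that no hypothesis on the density is needed.

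\begin{conjecture} \label{con:cremona}
The conclusion of part (1) of Corollary \ref{cor:cremona} holds for every fixed $n$ and every $d>0$.
\end{conjecture}

All of our results fix the dimension before letting $\ell \to \infty$. They do not exclude an infinite action of a given random group in some very large dimension, and in particular they do not decide whether the group is linear. They also leave open Gromov's conjecture for diffeomorphisms, where we know of no substitute for the inequalities of Section \ref{sec:prelim}.

\end{document}
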